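\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\HHm}{\mathcal H_{\mathrm m}}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\GLp}{\mathrm{GL}_2^+(\R)}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
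\newcommand{\MV}{\mu_{\mathrm{MV}}}
\newcommand{\tq}{\tilde q}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Rigidity of the Rel foliation]{Leaf Closures and Ergodic Measures for the Rel Foliation on Strata of Abelian Differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Rel (or absolute period) foliation on any component of a stratum of abelian differentials of genus at least three with at least two zeros. Outside finitely many proper $\SL$-orbit closures, we classify the closures of all leaves and all ergodic invariant Radon measures. We also prove a theorem of Mozes--Shah type there, in contrast with the examples of Chaika, Khalil and Smillie for the horocycle flow. In genus three we classify the closure of every leaf.
\end{abstract}

\maketitle

\section{Introduction}

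\subsection{Context and main results}

Strata of abelian differentials carry two kinds of motion that resemble unipotent flows on homogeneous spaces. One is the horocycle flow. The other is the \emph{Rel foliation}, also called the kernel, isoperiodic or absolute period foliation. Its leaves are obtained by moving the zeros relative to one another while all absolute periods stay fixed. On the space of tori with two marked points, both come from unipotent subgroups of $\SL\ltimes\R^2$.

For each of them one would like to know what survives of Ratner's classification of orbit closures and invariant measures \cite{Ra}, and of the theorem of Mozes and Shah on limits of ergodic measures \cite{MS}. For the horocycle flow, orbit closures can be fractal \cite{CSW}, and Chaika, Khalil and Smillie \cite{CKS} showed that the Mozes--Shah theorem fails. We show that the Rel foliation is rigid in all three respects, away from a proper subvariety.

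Throughout, $\HH$ is a connected component of a stratum of genus $g\ge3$ with $n\ge2$ zeros, $\HH_1$ is its unit area locus, and $\MV$ is the Masur--Veech measure. For $q\in\HH_1$, let $\FF(q)$ be the leaf through $q$, and let $\Lambda_q\subset\C$ be the closure of the group of absolute periods of $q$. This group is $\C$, a copy of $\R\times\Z$, or a lattice.

For such a group $\Lambda$, the surfaces whose absolute periods lie in $\Lambda$ form a closed suborbifold $\HH^\Lambda\subset\HH_1$, which is a union of leaves. Let $C(q)$ be the connected component of $\HH^{\Lambda_q}$ containing $q$. It carries a natural Lebesgue measure $\mu_{C(q)}$; see Section~\ref{sec:linear}. If $\Lambda_q=\C$, then $C(q)=\HH_1$ and the measure is $\MV$. If $\Lambda_q$ is a lattice, then $C(q)=\FF(q)$ is a closed leaf of torus covers.

\begin{thm}\label{thm:closures}
There is a finite union $\BB\subset\HH_1$ of proper $\SL$-orbit closures, which is a union of leaves, such that
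\[
\overline{\FF(q)}=C(q)\qquad\text{for every }q\in\HH_1\setminus\BB .
\]
In particular, a leaf outside $\BB$ is dense in $\HH_1$ if and only if its group of absolute periods is dense in $\C$.
\end{thm}

The same set $\BB$ appears in the next two results.

\begin{thm}\label{thm:measures}
The ergodic Rel-invariant Radon measures on $\HH_1\setminus\BB$ are exactly the positive multiples of the measures $\mu_{C(q)}$ with $q\notin\BB$.
\end{thm}

\begin{thm}\label{thm:limits}
Let $(\mu_k)$ be Rel-invariant probability measures on $\HH_1$ with weak-$*$ limit $\mu$. Suppose that $\e_k\to0$ and that $\Lambda_q$ is $\e_k$-dense in $\C$ for $\mu_k$-almost every $q$. Then the restriction of $\mu$ to $\HH_1\setminus\BB$ is a multiple of $\MV$.
\end{thm}

\begin{rem}
The exceptional set cannot be removed or made smaller in any essential way. For example, the double covers of a surface in $\HH(2)$, branched over its zero and over one moving point, form closed leaves in $\HH(5,1)$ whose periods are usually dense. Moreover, Lemma~\ref{lem:thin} shows that $\overline{\FF(q)}\ne C(q)$ for \emph{every} $q\in\BB$ that is not a torus cover.
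\end{rem}

Known results on orbit closures give ways to check that a surface is not exceptional.

\begin{cor}\label{cor:criteria}
A surface $q=(X,\omega)$ lies outside $\BB$ in each of the following cases.
\begin{enumerate}
\item The endomorphism ring of the Jacobian of $X$ is $\Z$.
\item $\HH=\HH^{\mathrm{hyp}}(g-1,g-1)$, and $q$ is not a translation cover of a surface of smaller genus.
\end{enumerate}
\end{cor}

In genus three we can also treat the leaves in $\BB$.

\begin{thm}\label{thm:three}
Let $g=3$ and $q\in\HH_1$. Let $\MM$ be the closure of $\SL\cdot\FF(q)$. Then either $\FF(q)$ is closed, or its closure is the image of a connected component of the locus of surfaces with absolute periods in $\Lambda_q$ in the normalization of $\MM$.
\end{thm}

\subsection{Comparison with homogeneous dynamics}

Transversally, the foliation is modelled on the action of $\Sp_{2g}(\Z)$ on $\Sp_{2g}(\R)/\Sp_{2g-2}(\R)$. Kapovich \cite{Ka} studied the orbit closures of this action using Ratner's theorem. Theorem~\ref{thm:closures} says that leaves outside $\BB$ are as large as the model allows.

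The difficulty is that the holonomy is only a pseudogroup inside $\Sp_{2g}(\Z)$. A leaf has complex dimension $n-1$, which can be $1$, while the corresponding leaf over the moduli space of abelian varieties has dimension $g(g-1)/2$. We do not determine this pseudogroup. We show that it contains enough groups of translations, and we apply Kronecker's theorem to them. Ratner's theorem is used only for Theorem~\ref{thm:three}.

\subsection{Comparison with the horocycle flow}

In \cite{CKS}, closed horocycles in $\HH(2)$ become dense while a definite part of their mass stays near one Teichm\"uller curve. Theorem~\ref{thm:limits} says that closed Rel leaves with increasingly dense periods cannot do this near any Teichm\"uller curve or closed leaf outside $\BB$.

Our proof uses two ingredients that also appear in \cite{CKS}: twists in cylinders, and irreducibility of the Kontsevich--Zorich cocycle on the balanced space. They lead to rigidity here because the whole group $\SL$ permutes the leaves. This lets us move a leaf into a cusp of our choice before studying it. The questions about the horocycle flow itself posed in \cite{CKS} are not addressed here.

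\subsection{Earlier work on the Rel foliation}

The problem of describing leaf closures is discussed in Zorich's survey \cite{Zo}. McMullen \cite{McM} used homogeneous dynamics to study the principal strata in genus two and three. Calsamiglia, Deroin and Francaviglia \cite{CDF} classified leaf closures in the Hodge bundle in every genus, by proving that the isoperiodic fibers are connected apart from one explicit exception. Hamenst\"adt \cite{Ha} gave another proof of ergodicity in principal strata. Winsor \cite{Wi2} gave another proof of the classification. The idea of using \cite{EMM} to bring a leaf to a convenient configuration appears there.

In other strata, Hooper and Weiss \cite{HW} and Ygouf \cite{Yg} found dense leaves, and Winsor \cite{Wi3} showed that every component has one. The closest earlier result is also due to Winsor \cite{Wi1}. Under a mild restriction on the component, he proved ergodicity and showed that non-dense leaves lie in an explicit countable union of suborbifolds, with similar results for the loci $\HH^\Lambda$. Those results concern typical periods. Theorem~\ref{thm:closures} makes no assumption on the periods or the component, and its exceptional set is closed. Outside principal strata and orbit closures of low rank, we know of no earlier classification of invariant measures. For the real Rel flows, see \cite{CW} and, in genus two, \cite{RR}.

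We leave the following open.

\begin{ques}
Does Theorem~\ref{thm:three} hold for the leaves in $\BB$ when $g\ge4$?
\end{ques}

\begin{ques}
In Theorem~\ref{thm:limits}, suppose that $\mu_k(\BB)=0$ for all $k$. Can mass accumulate on $\BB$ or escape to infinity?
\end{ques}

\subsection{Outline of the article}

Section~\ref{sec:background} fixes notation and states the results we quote. In Section~\ref{sec:sufficient} we deduce Theorems~\ref{thm:closures} and~\ref{thm:measures} from Theorem~\ref{thm:box}, which provides one small box with many translations in its holonomy. Section~\ref{sec:avoid} deduces Theorem~\ref{thm:limits}. The translations come from loops in an algebraic curve of meromorphic differentials on the sphere. We choose this curve in Section~\ref{sec:spheres} and prove Theorem~\ref{thm:box} in Section~\ref{sec:box}. Section~\ref{sec:inside} treats the exceptional set.

\section{Background}\label{sec:background}

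\subsection{Marked surfaces and the foliation}

Fix a closed oriented surface $S$ of genus $g$ and a set $\Sigma\subset S$ of $n$ points. Let $\HHm$ be the space of surfaces in $\HH$ marked by $(S,\Sigma)$. The mapping class group $\Mod$ of $(S,\Sigma)$ acts on it on the right, commuting with $\GLp$, and the quotient is $\HH$.

Let $H=H_1(S;\R)$, with its integer lattice $H_\Z$ and intersection form $\langle\cdot,\cdot\rangle$. A marked surface $\tq$ has a period homomorphism $p_{\tq}:H\to\C$, and $p_{\tq\phi}=p_{\tq}\circ\phi_*$ for $\phi\in\Mod$. In period coordinates, $\tq\mapsto p_{\tq}$ is the projection $H^1(S,\Sigma;\C)\to H^1(S;\C)$. The leaves in $\HHm$ are the connected components of its fibers, and the leaves in $\HH$ are their images. The group $\GLp$ permutes the leaves.

Let $\PP$ be the manifold of linear maps $p:H\to\C$ of area one. A \emph{box} is a relatively compact open set of unit area marked surfaces that period coordinates identify with $P\times D$. Here $P\subset\PP$ is open and $D$ is a ball in the kernel of the projection. A set is \emph{saturated} if it is a union of leaves. Closures of saturated sets are saturated.

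A measure is \emph{Rel-invariant} if, in every box, its lift is the product of a \emph{transverse measure} $\nu$ on $P$ with Lebesgue measure on $D$. The germ of $\nu$ at $p_{\tq}$ does not change as $\tq$ moves along a leaf, and $\phi\in\Mod$ transports it by $p\mapsto p\circ\phi_*$. The measure is \emph{ergodic} if every saturated Borel set is null or conull.

\subsection{Linear algebra of periods}\label{sec:linear}

Let $V$ be a subspace of a real vector space containing a lattice $\Delta$. We write $\widehat V$ for the smallest rational subspace containing $V$. Kronecker's theorem says that
\begin{equation}\label{eq:kronecker}
\overline{\Delta+V}=\Delta+\widehat V .
\end{equation}
For $p\in\PP$, put $K_p=\ker p$ and $\Lambda_p=\overline{p(H_\Z)}$. The subspace $K_p$ is symplectic of dimension $2g-2$, and it is Poincar\'e dual to the balanced space of \cite{CKS}. By \eqref{eq:kronecker}, $\widehat K_p=p^{-1}(\Lambda_p^0)$, where the superscript denotes the identity component.

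For $u\in H$, let $u^2$ denote the endomorphism $v\mapsto\langle u,v\rangle u$. Then
\begin{equation}\label{eq:bracket}
[u^2,v^2]=\langle u,v\rangle\big((u+v)^2-u^2-v^2\big).
\end{equation}
For a subspace $A\subset H$, let $\fs(A)$ be the span of the $u^2$ with $u\in A$. It is a copy of $\mathrm{Sym}^2A$, and it consists of the elements of $\mathfrak{sp}(H)$ with image in $A$. If $L$ is Lagrangian, then $\sigma\sigma'=0$ for $\sigma,\sigma'\in\fs(L)$, and $1+\fs(L)$ is the group of symplectic maps fixing $L$ pointwise. Each $\sigma\in\mathfrak{sp}(H)$ gives a vector field $X_\sigma(p)=p\sigma$ on $\PP$. It vanishes at $p$ exactly when $\sigma\in\fs(K_p)$.

Let $\PP^\Lambda=\PP\cap\mathrm{Hom}(H_\Z,\Lambda)$. If $\Lambda$ is a lattice, this set is discrete and we give it counting measure. If $\Lambda$ has dimension $e\in\{1,2\}$, it is a closed submanifold of dimension $2ge-1$. We give it the Haar measure of $\mathrm{Hom}(H_\Z,\Lambda)$ divided by the differential of the area. These transverse measures define the measures $\mu_{C(q)}$, up to scalars.

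Suppose that $e\ge1$. On a component of $\PP^\Lambda$, the subspace $A=p^{-1}(\Lambda^0)$ is constant and has dimension $2g-2+e$. The fields $X_\sigma$ with $\sigma\in\fs(A)$ are tangent to this component, and they preserve its measure because $\sigma$ has trace zero. They span its tangent spaces, because
\begin{equation}\label{eq:dim}
\dim\fs(A)-\dim\fs(K_p)=2ge-1=\dim\PP^\Lambda .
\end{equation}

The next lemma is the algebraic part of the homogeneous classification in \cite{Ka,CDF}. The proof follows an argument of Kazhdan and Margulis on transvections; see \cite[\S5]{De}.

\begin{lem}\label{lem:lie}
A Lie subalgebra $\fh\subset\mathfrak{sp}(H)$ that is defined over $\Q$ and contains $\fs(K_p)$ contains $\fs(\widehat K_p)$.
\end{lem}

\begin{proof}
Complexify, and let $A$ be a maximal complex subspace containing $K_p$ with $\fs(A)\subset\fh_\C$. For $\tau\in\mathrm{Aut}(\C)$ we also have $\fs(\tau A)\subset\fh_\C$. Since $g\ge3$, we have $\dim\tau A\ge2g-2>2\ge\dim A^\perp$. Thus $\langle u,v\rangle\ne0$ for a dense set of $(u,v)\in A\times\tau A$. By \eqref{eq:bracket} and continuity, $\fs(A+\tau A)\subset\fh_\C$. Maximality gives $\tau A\subset A$ for every $\tau$. Hence $A$ is defined over $\Q$ and contains $\widehat K_p$.
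\end{proof}

\subsection{Quoted results}

We use the following facts.

\begin{enumerate}
\item[(Q1)] Every closed $\SL$-invariant subset of $\HH_1$ is a finite union of orbit closures. Each orbit closure is locally the unit area part of finitely many subspaces of $H^1(S,\Sigma;\C)$ defined over $\R$, and there are countably many orbit closures \cite{EM}, \cite[Theorems 2.1, 2.2 and Proposition 2.16]{EMM}. The images of these subspaces in absolute cohomology are symplectic \cite{AEM}. Half their complex dimension is called the \emph{rank}.

\item[(Q2)] The algebraic hull of the Kontsevich--Zorich cocycle over $\HH$ is the full stabilizer of the tautological plane in the symplectic group \cite[Theorem 1.2]{EFW}. Since $\Sp(K_p)$ acts irreducibly on $\fs(K_p)$, every measurable $\GLp$-invariant subbundle of the bundle with fibers $\fs(K_p)$ is zero almost everywhere or is the whole bundle almost everywhere.

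\item[(Q3)] The closure of $\HH$ in the Hodge bundle contains a component of the minimal stratum $\HH(2g-2)$. Only one component of a given stratum accumulates at a given point of the minimal stratum \cite[\S5]{KZ}.

\item[(Q4)] Every component of $\HH(2g-2)$ contains a surface with $g$ disjoint cylinders whose core curves are independent in homology \cite[Theorem 1.10]{Wr1}.
\end{enumerate}

\section{A sufficient condition}\label{sec:sufficient}

Let $L\subset H$ be a rational Lagrangian, and let $\Delta$ be a lattice in $\fs(L)$ consisting of endomorphisms of $H_\Z$. We say that $\Delta$ \emph{acts on} a set $V\subset\HHm$ if the following holds:
\begin{quote}
whenever $\tq,\tq'\in V$, $\sigma\in\Delta$ and $p_{\tq'}=p_{\tq}(1+\sigma)$, there is $\phi\in\Mod$ with $\phi_*=1+\sigma$ such that $\tq'$ and $\tq\phi$ lie on the same leaf of $\HHm$.
\end{quote}
The element $\sigma$ may be arbitrarily large, and the path in the leaf may leave $V$.

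\begin{thm}\label{thm:box}
There are a box $\Omega=P\times D$, rational Lagrangians $L_1,\dots,L_r$ and lattices $\Delta_j\subset\fs(L_j)$ acting on $\Omega$ such that, for every $p\in P$,
\[
\dim(L_j\cap K_p)=g-2\quad(1\le j\le r),\qquad
\sum_{j=1}^r\fs(L_j\cap K_p)=\fs(K_p).
\]
\end{thm}

We fix these objects and assume the theorem until the end of Section~\ref{sec:avoid}.

\subsection{The exceptional set}

Let $\BB$ be the set of $q\in\HH_1$ such that $\SL\cdot\FF(q)$ misses the image of $\Omega$. It is closed, saturated, $\SL$-invariant and proper. By (Q1) it is a finite union of proper orbit closures, so it has empty interior. Each of these orbit closures has rank less than $g$, since otherwise its saturation would have interior.

For $C=C(q)$, let $C^*$ be the set of $q'\in C\setminus\BB$ with $\Lambda_{q'}=\Lambda_q$.

\begin{lem}\label{lem:thin}
If $\Lambda_q$ is not a lattice, then $C^*$ is connected, dense and conull in $C$.
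\end{lem}

\begin{proof}
It suffices to show that $C\setminus C^*$ is locally contained in countably many submanifolds of codimension at least two. Locally, points of $\BB$ satisfy $\Re p,\Im p\in T$ for one of finitely many proper symplectic subspaces $T\subset H^1(S;\R)$. Each $T$ has codimension at least two.

If $\Lambda_q=\C$, the other points of $C\setminus C^*$ satisfy $K_p\subset A$ for some rational hyperplane $A$. This condition has codimension $2g-2$.

Otherwise, rotate so that $\Lambda_q^0=\R$. Along $C$ the class $\Im p$ is locally constant, and $\Re p$ varies in an affine hyperplane that misses the origin. At a point of $C\setminus C^*$, the class $\Re p$ lies in some $T$ or in a rational plane. These subspaces meet the hyperplane in codimension at least two.
\end{proof}

\subsection{Translations in the holonomy}

For $p\in P$, set
\[
\fk_j(p)=\fs(L_j\cap K_p),\qquad W_j(p)=\widehat{\fk_j(p)}\subset\fs(L_j).
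\]
We call the fibers of $p\mapsto p|_{L_j}$ the \emph{$j$-fibers}. On a $j$-fiber, $\fk_j$ and $W_j$ are constant, and each $\sigma\in\fs(L_j)$ acts by the translation $p\mapsto p+p\sigma$. The kernel of $\sigma\mapsto p\sigma$ on $\fs(L_j)$ is $\fk_j(p)$. By \eqref{eq:kronecker},
\begin{equation}\label{eq:closure}
p\,W_j(p)\subset\overline{p\,\Delta_j}.
\end{equation}
Invariance of a set or a measure on $P$ will always refer to the partially defined maps of $P$.

\begin{lem}\label{lem:translations}
\leavevmode
\begin{enumerate}
\item Let $Z\subset\HH_1$ be closed and saturated, and let $Z_P\subset P$ be the set of periods of the points of $\Omega$ over $Z$. If $p\in Z_P$, $w\in W_j(p)$ and $p+pw\in P$, then $p+pw\in Z_P$.
\item Let $\nu$ be a finite transverse measure on $P$ of a Rel-invariant measure. Then almost every conditional measure of $\nu$ on a $j$-fiber is invariant under $\Delta_j$ and under $W_j(p)$.
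\end{enumerate}
\end{lem}

\begin{proof}
Since $\Delta_j$ acts on $\Omega$, the relatively closed set $Z_P$ is $\Delta_j$-invariant. Thus (1) follows from \eqref{eq:closure}.

For the same reason, if $\sigma\in\Delta_j$ and both $p$ and $p(1+\sigma)$ lie in $P$, then $1+\sigma$ carries the germ of $\nu$ at the first point to its germ at the second. So $\nu$ is $\Delta_j$-invariant. The group $\Delta_j$ is countable and preserves the $j$-fibers, so almost every conditional measure is invariant as well. Testing against compactly supported continuous functions and using \eqref{eq:closure} gives (2).
\end{proof}

The subspaces $\fk_j(p)$ depend real analytically on $p$, but the $W_j(p)$ are discontinuous. Let $\psi$ be a real analytic map from a connected manifold to $P$. Let $W_j(\psi)$ be the smallest rational subspace containing all the $\fk_j(\psi(t))$. There are countably many rational subspaces, so
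\begin{equation}\label{eq:generic}
W_j(\psi(t))=W_j(\psi)\quad\text{off countably many proper analytic subsets.}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:closures}}

\begin{prop}\label{prop:interior}
If $q\notin\BB$ and $\Lambda_q$ is not a lattice, then $\overline{\FF(q)}$ has non-empty interior in $C(q)$.
\end{prop}

\begin{proof}
The statement is $\SL$-equivariant, so we may assume that $q$ has a lift in $\Omega$, with period $p_0$. Let $Z=\overline{\FF(q)}$ and $\Lambda=\Lambda_q$. Then $Z_P\subset\PP^\Lambda$.

Consider all real analytic maps $\psi$ from a connected neighborhood of $0$ in some Euclidean space to $P$, with image in $Z_P$ and $\psi(0)=p_0$. Choose one whose maximal rank $d$ is as large as possible. For each $j$, consider
\[
(t,w)\longmapsto\psi(t)(1+w),\qquad w\in W_j(\psi),
\]
on a small neighborhood of $(0,0)$. By \eqref{eq:generic} and Lemma~\ref{lem:translations}(1), it takes values in $Z_P$ for a dense set of $t$, and hence for all $t$. Its rank is therefore at most $d$. So if $t$ is near $0$ and $\psi$ has rank $d$ at $t$, then $\psi(t)W_j(\psi)$ lies in the image of $d\psi_t$.

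Near such a point $t$, the image of $\psi$ is a $d$-dimensional submanifold $Y\subset Z_P$. The fields $X_w$ with $w\in W_j(\psi)$ are tangent to $Y$ for all $j$. The same is then true for the Lie algebra $\fh$ generated by the $W_j(\psi)$.

This algebra is defined over $\Q$. It contains $\fs(K_{p_0})$ by Theorem~\ref{thm:box}, so it contains $\fs(\widehat K_{p_0})$ by Lemma~\ref{lem:lie}. Points of rank $d$ are dense, so we may take $t$ close to $0$. Then \eqref{eq:dim} gives
\[
d\ge\dim\psi(t)\fh\ge\dim p_0\fh\ge\dim\PP^\Lambda .
\]
Thus $Y$ is open in $\PP^\Lambda$, and the image of $Y\times D$ is an open subset of $C(q)$ contained in $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closures}]
We may assume that $\Lambda_q$ is not a lattice. Let $C=C(q)$ and $Z=\overline{\FF(q)}$. The boundary $\partial Z$ of $Z$ in $C$ is closed, saturated and nowhere dense in $C$. By Proposition~\ref{prop:interior}, it contains no point of $C^*$. Hence $Z\cap C^*$ is open and closed in $C^*$, and it contains $q$. Lemma~\ref{lem:thin} gives $Z=C$.
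\end{proof}

\subsection{Proof of Theorem~\ref{thm:measures}}

\begin{prop}\label{prop:unique}
Let $C=C(q)$, where $\Lambda=\Lambda_q$ is not a lattice. Every Rel-invariant Radon measure $\mu$ on $\HH_1\setminus\BB$ that is carried by $C^*$ is a multiple of $\mu_C$.
\end{prop}

\begin{proof}
Assume that $\mu\ne0$. Its support is saturated, so after applying an element of $\SL$ we may assume that its transverse measure $\nu$ on $P$ is non-zero. Shrinking $P$ for this proof, we may also assume that $\nu$ is finite.

For a tuple $\mathbf W=(W_1,\dots,W_r)$ of rational subspaces, let $P_{\mathbf W}$ be the set where $W_j(p)=W_j$ for all $j$. Let $\nu_{\mathbf W}$ be the restriction of $\nu$ to this set. These countably many sets partition $P$. We claim that
\begin{equation}\label{eq:killed}
\int X_w\varphi\,d\nu_{\mathbf W}=0\qquad\text{for all }\varphi\in C_c^\infty(P)
\end{equation}
whenever $w\in W_j$ for some $j$.

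On a $j$-fiber, $X_w$ is a constant vector $v$, and only fibers that meet $P_{\mathbf W}$ and have $v\ne0$ matter. By Lemma~\ref{lem:translations}(2), the conditional measure on almost every such fiber is locally the product of Lebesgue measure on lines parallel to $v$ with some other measure. By \eqref{eq:generic}, the set $P_{\mathbf W}$ is null or conull on each segment in $P$ parallel to $v$. The restriction to $P_{\mathbf W}$ is therefore still such a product. This proves the claim.

The elements $w$ satisfying \eqref{eq:killed} form a Lie algebra. By Theorem~\ref{thm:box} and Lemma~\ref{lem:lie}, it contains $\fs(\widehat K_p)$ for every $p\in P_{\mathbf W}$.

Let $Y$ be a component of $P\cap\PP^\Lambda$ with $\nu(Y)>0$, and let $A$ be the value of $p^{-1}(\Lambda^0)$ on $Y$. Then $\widehat K_p=A$ for $\nu$-almost every $p\in Y$. Summing over $\mathbf W$, we see that $\nu|_Y$ is annihilated by all $X_\sigma$ with $\sigma\in\fs(A)$. These fields span the tangent spaces of $Y$ and preserve its natural measure. Hence $\nu|_Y$ is a multiple of that measure.

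Thus $\mu=c\,\mu_C$ on a non-empty open subset of $C$, and therefore on its saturation. By Theorem~\ref{thm:closures}, the saturation contains $C^*$, which is conull for both measures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measures}]
The group $\Lambda_q$ is a Borel function of $q$ that is constant on leaves, and each $\HH^\Lambda$ has countably many components. So an ergodic measure is carried by one set $C^*$. If the group is a lattice, then $C$ is a single leaf and the conclusion is immediate. Otherwise Proposition~\ref{prop:unique} applies.

Conversely, suppose that $C$ is not a single leaf. Applying the proposition to the restriction of $\mu_C$ to a saturated Borel set shows that $\mu_C$ is ergodic.
\end{proof}

\section{Avoidance of special periods}\label{sec:avoid}

The goal of this section is Theorem~\ref{thm:limits}. The point is that a $j$-fiber passing very close to a locus of special periods has nearly continuous translations transverse to that locus. Fix a rational hyperplane $A\subset H$, and let $\mathcal S=\{p\in P:K_p\subset A\}$.

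\begin{lem}\label{lem:avoid}
Let $Q\subset\mathcal S$ be compact, let $1\le j\le r$, and let $\eta>0$. There is an open neighborhood $N$ of $Q$ with the following property. If $\lambda$ is a $\Delta_j$-invariant probability measure on $P$, carried by one $j$-fiber on which $L_j\cap K_p\not\subset A$, then $\lambda(N)\le\eta$.
\end{lem}

\begin{proof}
Suppose not. Then there are such measures $\lambda_k$ converging weakly on $P$ to a measure $\lambda$ with $\lambda(Q)\ge\eta$. We may assume that their fibers contain points $p_k\to p_\infty\in Q$. The measure $\lambda$ is carried by the $j$-fiber of $p_\infty$.

Choose a rational subspace $W\subset\fs(L_j)$ of least dimension that contains infinitely many of the $\fk_j(p_k)$, and pass to this subsequence. By minimality, each non-trivial character of the torus $W/(W\cap\Delta_j)$ is non-trivial on $\fk_j(p_k)$ for all large $k$. So the images of the $\fk_j(p_k)$ become dense in this torus.

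Thus every $w\in W$ is a limit of elements $\sigma_k+\kappa_k$ with $\sigma_k\in\Delta_j$ and $\kappa_k\in\fk_j(p_k)$. Then $p_k\sigma_k\to p_\infty w$. It follows that $\lambda$ is invariant under $W$.

Choose unit vectors $u_k\in(L_j\cap K_{p_k})\setminus A$. We may assume that $u_k\to u_\infty\in L_j\cap K_{p_\infty}$. Let $Q'$ be the intersection of $Q$ with the fiber of $p_\infty$. For $p\in Q'$, the vector $u_\infty$ lies in the symplectic space $K_p$, so it is not orthogonal to $K_p$. By compactness, we can fix $u=u_k$ that is not orthogonal to $K_p$ for any $p\in Q'$. Note that $u^2\in W$.

For $p\in Q'$ and $t\ne0$, the kernel of $p(1+tu^2)$ consists of the vectors $v-t\langle u,v\rangle u$ with $v\in K_p\subset A$. Since $u\notin A$, this kernel is not contained in $A$. The translates $Q'(1+tu^2)$ are therefore pairwise disjoint. For small $t$ they lie in $P$ and have the same measure. Hence $\lambda(Q)=\lambda(Q')=0$, a contradiction.
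\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
The limit $\mu$ is Rel-invariant. By Proposition~\ref{prop:unique}, it suffices to show that $\{q\notin\BB:\Lambda_q\ne\C\}$ is $\mu$-null. Suppose that it is not. After applying one element of $\SL$ to all the measures, the transverse measure $\nu$ of $\mu$ on $P$ satisfies $\nu(Q)>0$ for some rational hyperplane $A$ and some compact $Q\subset\mathcal S$.

Let $\nu_k\to\nu$ be the transverse measures of the $\mu_k$. Their masses are bounded. For $p\in\mathcal S$, the group $\Lambda_p$ lies in $p(H_\Z+A)$. This is a union of parallel lines whose spacing is bounded below on $\mathcal S$, because $P$ is relatively compact. So $\nu_k(\mathcal S)=0$ for large $k$.

By Theorem~\ref{thm:box}, the spaces $L_j\cap K_p$ span $K_p$. Thus $P\setminus\mathcal S$ is covered by the $r$ sets $\{p:L_j\cap K_p\not\subset A\}$, and the $j$-th set is a union of $j$-fibers. Disintegrate $\nu_k$ on each of them and apply Lemmas~\ref{lem:translations}(2) and~\ref{lem:avoid}. For every $\eta>0$ we obtain an open set $N\supset Q$ with $\nu_k(N)\le r\eta\,\nu_k(P)$ for all large $k$. Hence $\nu(Q)=0$, a contradiction.
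\end{proof}

\section{Choice of an isoresidual curve}\label{sec:spheres}

Stretching $g$ independent cylinders to infinite height turns a translation surface into a differential on the sphere with $2g$ simple poles. In this limit, Rel leaves become algebraic varieties on which the residues are fixed. Such varieties are studied in \cite{CGPT}. We need one fact about their monodromy, which we prove directly.

Let $m_1,\dots,m_n$ be the orders of the zeros in $\HH$. Since $n\ge2$, we can choose distinct real numbers $c_1,\dots,c_n$ with $\sum m_\ell c_\ell=0$. Put $\kappa=\frac12\sum m_\ell c_\ell^2>0$, and consider
\[
\omega=\frac{\prod_{\ell}(1-\e c_\ell z)^{m_\ell}}{f(z)}\,dz,\qquad
f(z)=\prod_{i=1}^g(z-x_i)(z-y_i).
\]
Let $\XX$ be the variety of $(\e,x,y)\in\C^{1+2g}$ such that the roots of $f$ are distinct, have sum zero, and are not roots of the numerator. The form $\omega$ has simple poles at the roots of $f$ and no other poles. For $\e\ne0$ its zeros have orders $m_1,\dots,m_n$. For $\e=0$ it has one zero, at infinity.

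Call a point of $\XX$ \emph{matched} if the residues at $x_i$ and $y_i$ are opposite for every $i$. For $i\ne j$, put
\[
d_i=x_i-y_i,\qquad
\chi_{ij}=\frac{(x_i-x_j)(y_i-y_j)}{(x_i-y_j)(y_i-x_j)} .
\]
The following is a degenerate case of Rauch's variational formula.

\begin{lem}\label{lem:rauch}
Near a point of $\XX$ with $\e=0$, the parameter $\e$ and the residues (subject to having sum zero) are local coordinates. On the curve through this point along which the residues are constant,
\[
\log\chi_{ij}(\e)=\log\chi_{ij}(0)-\frac{\kappa}{2g-3}\,d_i(0)\,d_j(0)\,\e^2+O(\e^3).
\]
\end{lem}

\begin{proof}
A variation $\dot f$ of $f$ has degree at most $2g-2$. Suppose that it fixes the residues to first order, with $\e=0$. Then $-\dot f\,dz/f^2$ has no residues, and its poles have order at most two. Its primitive vanishing at infinity is $R/f$ for a polynomial $R$. This primitive is $O(z^{-2g-1})$, so $R=0$ and $\dot f=0$. The first assertion follows by counting dimensions.

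The numerator of $\omega$ is $1-\kappa\e^2z^2+O(\e^3)$. So along the curve we have $f_\e=f+\e^2\dot f+O(\e^3)$. The coefficient of $\e^2$ in $\omega$ has no residues, and hence
\[
\Big(-\frac{\kappa z^2}{f}-\frac{\dot f}{f^2}\Big)dz=d\Big(\frac Rf\Big),
\qquad R(z)=\frac{\kappa}{2g-3}z^3+O(z^2),
\]
for a polynomial $R$. Comparing double poles at a root $\zeta$ of $f$ gives $\dot f(\zeta)=R(\zeta)f'(\zeta)$. Thus $\zeta$ moves by $-\e^2R(\zeta)+O(\e^3)$.

With $\rho(s,t)=(R(s)-R(t))/(s-t)$, the coefficient of $\e^2$ in $\log\chi_{ij}$ is
\[
-\rho(x_i,x_j)-\rho(y_i,y_j)+\rho(x_i,y_j)+\rho(y_i,x_j).
\]
Only the term $\frac{\kappa}{2g-3}st$ of $\rho$ contributes, and it gives the stated formula.
\end{proof}

Let $\XX_0$ be the set of matched points with $\e=0$. By Lemma~\ref{lem:rauch}, it is a smooth variety of pure dimension $g$.

\begin{lem}\label{lem:finite}
The map $d=(d_1,\dots,d_g):\XX_0\to\C^g$ is open.
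\end{lem}

\begin{proof}
It suffices to show that its fibers are finite. They are quasi-affine, so it suffices to show that they are bounded.

Suppose that a fiber is unbounded. Along a sequence in it, rescale $z$ so that the largest root of $f$ has modulus one, and pass to a limit $f_\infty$. In the limit $x_i=y_i$ for all $i$. The roots of $f_\infty$ have sum zero and are not all zero, so it has $k\ge2$ distinct roots.

A small circle about one of these roots eventually encloses only complete pairs $\{x_i,y_i\}$. Hence $dz/f_\infty$ has no residues. Its primitive vanishing at infinity is a rational function of degree $2g-k\le2g-2$. But it vanishes at infinity to order $2g-1$, which is impossible.
\end{proof}

\begin{prop}\label{prop:curve}
Every non-empty open subset of $\XX_0$ contains a point $\xi$ with the following property. There is a connected smooth algebraic curve $F\subset\XX\cap\{\e\ne0\}$, consisting of matched points with the same residues, such that:
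\begin{enumerate}
\item $\xi$ lies in the closure of $F$;
\item the vectors of winding numbers of $(\chi_{ij})_{i<j}$ along loops in $F$ span $\R^{g(g-1)/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:finite}, we can choose $\xi$ so that $d_1,\dots,d_g$ are algebraically independent over $\Q$. The points of $\XX$ with the same residues as $\xi$ form an algebraic set, which is a smooth curve near $\xi$. Let $F$ be its irreducible component through $\xi$, with the singular points and the points with $\e=0$ removed.

If (2) fails, then some non-trivial monomial $\chi=\prod_{i<j}\chi_{ij}^{e_{ij}}$, with $e_{ij}\in\Z$, has winding number zero on every loop in $F$. This rational function has no zeros or poles on $F$. It also has order zero at each puncture, so it is constant. Lemma~\ref{lem:rauch} then gives $\sum_{i<j}e_{ij}d_id_j=0$ at $\xi$, contrary to our choice.
\end{proof}

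\section{Proof of Theorem~\ref{thm:box}}\label{sec:box}

We first turn loops in $F$ into paths in $\HHm$ along which half of the absolute periods are fixed. We then fix the other half by shearing and stretching cylinders. This gives one Lagrangian, and (Q2) supplies the rest.

\subsection{Gluing}

At a matched point, a neighborhood of each pole is a half-infinite cylinder. The cylinders at $x_i$ and $y_i$ have opposite holonomy. For small $\delta>0$, cut them along the closed geodesics through $x_i+\delta$ and $y_i+\delta$. Discard the ends, and glue the two boundary circles so that these points are identified. Doing this for every $i$ gives a translation surface of genus $g$ with $g$ distinguished cylinders. It varies continuously in the Hodge bundle with $\delta$ and with the matched point, and one $\delta$ works on any compact set of matched points.

By (Q3), the closure of $\HH$ contains a component $\HH^0$ of the minimal stratum. Take a surface in $\HH^0$ as in (Q4). Cutting it along the $g$ core curves leaves a sphere with $2g$ holes. Attach half-infinite cylinders, place the zero at infinity, and make an affine change of coordinate. The result is a point of $\XX_0$.

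Gluing recovers the original surface, up to changing the heights and twists of the cylinders. So all nearby points of $\XX_0$ glue to surfaces in $\HH^0$. Choose $\xi$ among them, and $F$, as in Proposition~\ref{prop:curve}. The surfaces glued from $F$ lie in one component of our stratum, and they accumulate on $\HH^0$. By (Q3), they lie in $\HH$.

Mark one of these surfaces and call it $\tq_0$. Let $\alpha_1,\dots,\alpha_g$ be its oriented core curves, where $\alpha_i$ goes positively around $x_i$. Let $L$ be the Lagrangian that they span. Let $\beta_i$ be a curve obtained by closing up an arc in the cut sphere from $y_i+\delta$ to $x_i+\delta$, so that $\langle\alpha_i,\beta_j\rangle=\delta_{ij}$.

Let $\mathcal C\subset\HHm$ be the open set on which all the $\alpha_i$ are core curves of cylinders. On $\mathcal C$ we write $a_i=p(\alpha_i)\ne0$ and $b_i=p(\beta_i)$. A path in $\mathcal C$ is \emph{isoresidual} if $a=(a_i)$ is constant along it.

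For $t\in\C^g$ with all $\Im t_i\ge0$, define $D_t:\mathcal C\to\mathcal C$ as follows. Cut the $i$-th cylinder along a core geodesic, and insert the cylinder made from the parallelogram with sides $a_i$ and $t_ia_i$. For real $t_i$ this is a twist. The map $D_t$ fixes $a$ and adds $t_ia_i$ to $b_i$. It depends continuously on $t$, and it is linear and invertible in period coordinates. It commutes with mapping classes that fix each oriented curve $\alpha_i$.

\begin{lem}\label{lem:loops}
There are mapping classes $\phi_1,\dots,\phi_N$ fixing each oriented curve $\alpha_i$ such that:
\begin{enumerate}
\item $(\phi_k)_*=1+\sigma_k$, where $\sigma_1,\dots,\sigma_N$ is a basis of $\fs(L)$;
\item $\tq_0$ is joined to $\tq_0\phi_k$ by an isoresidual path.
\end{enumerate}
\end{lem}

\begin{proof}
Choose finitely many based loops generating $\pi_1(F)$, and take $\delta$ small enough for all of them. Each glues to a loop in $\HH$. This lifts to an isoresidual path from $\tq_0$ to $\tq_0\phi$, where $\phi$ fixes each $\alpha_i$. Thus $\phi_*=1+\sigma$ with $\sigma\in\fs(L)$, and $\sigma\beta_i=\sum_jn_{ij}\alpha_j$ for a symmetric integer matrix $(n_{ij})$.

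The form $d\log\frac{z-x_j}{z-y_j}$ has integral $2\pi\sqrt{-1}$ over $\alpha_j$ and integral zero over the other core curves. For $i\ne j$, its integral along an arc from $y_i$ to $x_i$ is a branch of $\log\chi_{ij}$. Moving the endpoints by a small $\delta$ does not change winding numbers. Hence $n_{ij}$ is the winding number of $\chi_{ij}$ along the loop.

By Proposition~\ref{prop:curve}, the off-diagonal parts of these matrices span all off-diagonal symmetric matrices. Twisting the $i$-th cylinder through a full turn is another isoresidual path, and it gives $\sigma=\alpha_i^2$. Together these elements span $\fs(L)$, and we choose a basis among them.
\end{proof}

\subsection{From isoresidual paths to paths in leaves}

\begin{prop}\label{prop:one}
The lattice $\Delta=\sum_k\Z\sigma_k$ acts on a non-empty open subset of $\HHm$.
\end{prop}

\begin{proof}
The map $a:\mathcal C\to\C^g$ is a submersion, so the paths of Lemma~\ref{lem:loops} persist in nearby fibers. There are therefore a relatively compact open neighborhood $V_0\subset\mathcal C$ of $\tq_0$, convex in period coordinates, and a compact set $\mathcal K\subset\mathcal C$ with the following property. Every $\tq\in V_0$ is joined to each $\tq\phi_k^{\pm1}$ by an isoresidual path in $\mathcal K$.

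Let $\tq,\tq'\in V_0$ have periods $p$ and $p'=p(1+\sigma)$, where $\sigma\in\Delta$. Choose a lattice path $0=\tau_0,\tau_1,\dots,\tau_m=\sigma$ with steps $\pm\sigma_k$ that stays within a fixed distance of the segment $[0,\sigma]$. Since $p\sigma=p'-p$ is bounded, the maps $p\tau_l$ are bounded by a constant independent of $\tq$, $\tq'$, $\sigma$ and $l$.

Put $\psi_0=1$, and put $\psi_{l+1}=\phi_k^{\pm1}\psi_l$ if $\tau_{l+1}-\tau_l=\pm\sigma_k$. Then $(\psi_l)_*=1+\tau_l$. Translating the path from $\tq$ to $\tq\phi_k^{\pm1}$ by $\psi_l$ gives an isoresidual path from $\tq\psi_l$ to $\tq\psi_{l+1}$. Its periods have the form
\[
p''(1+\tau_l)=p''+p\tau_l ,
\]
where $p''$ is the period of a point of $\mathcal K$ with $p''|_L=p|_L$. So they are uniformly bounded.

Concatenate the segment from $\tq'$ to $\tq$ in $V_0$ with these paths. We get an isoresidual path $\gamma$ from $\tq'$ to $\tq\psi_m$. Both endpoints have period $p'$, and
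\[
|b_i(\tq')-b_i(\gamma(s))|\le T|a_i|
\]
for all $i$ and $s$, with a constant $T$ independent of $\tq$, $\tq'$ and $\sigma$. Let $t^0=(\sqrt{-1}\,T,\dots,\sqrt{-1}\,T)$, and set
\[
t_i(s)=t^0_i+\frac{b_i(\tq')-b_i(\gamma(s))}{a_i}.
\]
Then $\Im t_i(s)\ge0$, and all absolute periods are constant along $s\mapsto D_{t(s)}\gamma(s)$. This path lies in a leaf, and it joins $D_{t^0}\tq'$ to $(D_{t^0}\tq)\psi_m$.

Finally, $D_{t^0}$ fixes $a$ and changes $b$ by a function of $a$. So the relation $p'=p(1+\sigma)$ holds after applying $D_{t^0}$ to a pair of surfaces exactly when it holds before. Thus $\Delta$ acts on the open set $D_{t^0}V_0$.
\end{proof}

\subsection{Varying the Lagrangian}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Call a rational Lagrangian $L$ \emph{accessible at} $\tq$ if some lattice in $\fs(L)$ acts on a neighborhood of $\tq$. This condition is open and $\Mod$-equivariant. It is also $\GLp$-invariant, because $\GLp$ permutes leaves, commutes with $\Mod$, and acts on periods by postcomposition. Therefore
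\[
\mathfrak w(\tq)=\sum_{L\text{ accessible at }\tq}\fs(L\cap\ker p_{\tq})\ \subset\ \fs(\ker p_{\tq})
\]
defines a Borel $\GLp$-invariant family of subspaces over $\HH$. By ergodicity, its dimension is almost everywhere constant.

We always have $\dim(L\cap\ker p)\ge g-2\ge1$. So Proposition~\ref{prop:one} shows that $\mathfrak w$ is non-zero on a non-empty open set. By (Q2), $\mathfrak w(\tq)=\fs(\ker p_{\tq})$ almost everywhere.

For almost every $\tq$, we also have $\dim(L\cap\ker p_{\tq})=g-2$ for all rational Lagrangians $L$. Choose a unit area surface with both properties, and finitely many accessible Lagrangians $L_1,\dots,L_r$ that suffice for the sum. The two conditions in the theorem are open, so a small box around this surface has the required properties.
\end{proof}

This completes the proofs of Theorems~\ref{thm:closures}, \ref{thm:measures} and~\ref{thm:limits}.

\section{The exceptional set}\label{sec:inside}

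We use a theorem of Filip \cite{Fi}. An orbit closure $\MM$ is quasi-projective. If it has rank $s$ and field of definition $\mathbb K$, then the Jacobians of its surfaces have a factor of dimension $s[\mathbb K:\Q]$ with real multiplication by $\mathbb K$, and $\omega$ is an eigenform on this factor. In particular $s[\mathbb K:\Q]\le g$; see also \cite{Wr2}.

\begin{proof}[Proof of Corollary~\ref{cor:criteria}]
The orbit closures in $\BB$ have rank less than $g$. So either Filip's factor is proper or $\mathbb K\ne\Q$, and in both cases the Jacobian has an endomorphism outside $\Z$. This proves (1).

Apisa \cite{Ap} proved that, in hyperelliptic components with $g\ge3$, every orbit is closed, dense, or contained in a locus of branched covers. The maximal orbit closures in $\BB$ are proper. They contain leaves, so they are not closed orbits. This proves (2).
\end{proof}

For any $q$, the set $\SL\cdot\FF(q)$ is an analytic image of a connected manifold. By (Q1), its closure $\MM$ is therefore a single orbit closure, and it is saturated. If $\MM$ has rank $g$, then $\MM=\HH_1$ and $q\notin\BB$, so Theorem~\ref{thm:closures} applies. When $g=3$, an orbit closure of rank two is defined over $\Q$. So Theorem~\ref{thm:three} reduces to the next proposition, which holds in every genus.

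\begin{prop}
The conclusion of Theorem~\ref{thm:three} holds if $\MM$ has rank one, or has rank two and is defined over $\Q$.
\end{prop}

\begin{proof}
We may replace $\MM$ by a finite cover of its normalization that is a manifold and carries a level structure.

In rank one, the leaves are all closed or all dense; see \cite{Yg}. Indeed, $\SL$ acts transitively on the leaves, and the stabilizer of a leaf is the monodromy group of the tautological plane. This group is Zariski dense \cite[\S4]{EFW}, so it is discrete or dense. If $\FF(q)$ is dense, then all of $\MM$ has periods in $\Lambda_q$, as required.

In rank two, allow all areas. Filip's factor gives an algebraic map $\Phi$ from $\MM$ to the five-dimensional space $\mathcal A$ of polarized abelian surfaces with level structure and a non-zero holomorphic one-form. This map preserves periods. Both $\MM$ and $\mathcal A$ submerse locally to the four-dimensional space of periods. If $d\Phi$ has rank four everywhere, then the leaves are components of fibers of $\Phi$, and so they are closed.

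Otherwise $\Phi$ is dominant. It is then a locally trivial fibration over a Zariski open set $V$, and the fibers have finitely many components \cite{Ve}. Applying an element of $\GLp$, we may assume that $\Phi(q)\in V$. Let $\ell$ be the isoperiodic leaf of $\mathcal A$ through $\Phi(q)$. It is an immersed connected complex curve, and its lift to marked abelian surfaces is the whole fiber of the period map \cite{McM}.

By Ratner's theorem, the periods of genus two satisfy the following dichotomy \cite{CDF,McM}. Either the $\SL\times\Sp_4(\Z)$-orbit of $p$ is closed, or the closure of its $\Sp_4(\Z)$-orbit is a union of components of $\PP^{\Lambda_p}$, of positive dimension. Here the first case is excluded, because $\SL\cdot\FF(q)$ is dense in an orbit closure of rank two. Having non-empty interior is unaffected by passing to a commensurable lattice. So $\overline\ell$ has non-empty interior in the locus $\mathcal A^\Lambda$ of forms with the area of $q$ and periods in $\Lambda=\Lambda_q$.

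The set $\ell\cap V$ is the complement of a discrete subset of $\ell$, so it is connected and dense in $\ell$. By path lifting, $\FF(q)$ contains a component of the fiber over each of its points. Trivialize $\Phi$ over a small ball in $V$ centered at a point of $\ell$ that is interior to $\overline\ell$. One of the finitely many fiber components lies in $\FF(q)$ over a somewhere dense subset of $\mathcal A^\Lambda$. Hence $\overline{\FF(q)}$ has non-empty interior in $\Phi^{-1}(\mathcal A^\Lambda)$.

Let $C$ be the component of $\Phi^{-1}(\mathcal A^\Lambda)$ containing $q$. What we have proved applies to every $q'\in C$ that has $\Lambda_{q'}=\Lambda$ and lies in no proper saturated orbit closure in $\MM$. There are countably many such orbit closures, and they have rank one. As in Lemma~\ref{lem:thin}, these points $q'$ form a connected dense subset of $C$. The boundary argument in the proof of Theorem~\ref{thm:closures} gives $\overline{\FF(q)}=C$.
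\end{proof}

\section{Concluding remarks}

The mechanism behind Theorem~\ref{thm:closures} is a dimension count. Near a cusp with $g$ long cylinders, the holonomy contains a lattice of rank $g(g+1)/2$. It acts by translations on a space of dimension $2g-1$. For $g\ge3$ the rank exceeds the dimension, so typical orbits are not discrete. For $g=2$ the two numbers are equal. Lemma~\ref{lem:lie} also fails in that case, because of eigenforms for real multiplication.

The analog of (Q2) holds over every orbit closure. The main obstacle to extending the method to $\BB$ is therefore Proposition~\ref{prop:curve}, whose proof uses that the limiting curves are rational. We do not have a substitute for it on a general orbit closure of higher rank.

\end{document}
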